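\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,dsfont}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}
\newcommand{\Cc}{\mathcal C}\newcommand{\Uc}{\mathcal U}\newcommand{\Vc}{\mathcal V}
\newcommand{\Wc}{\mathcal W}\newcommand{\Hc}{\mathcal H}
\newcommand{\nr}[1]{\left\Vert #1\right\Vert}
\newcommand{\1}[1]{\mathds 1_{\{#1\}}}
\newcommand{\s}{\sigma}\newcommand{\en}{\epsilon_n}\newcommand{\f}{\varphi}\newcommand{\af}{\mathfrak a}
\newcommand{\stepp}{\smallskip\noindent$\bullet$\quad}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

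\title[Time-periodic $N$-body systems]{Failure of asymptotic completeness for time-periodic short-range $N$-body systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a small, non-negative, short-range and time-periodic pair potential for which $N$ identical particles on the line are not asymptotically complete. For some states the kinetic energy goes to infinity. The potential decays like $|y|^{-\rho}$ for any given $\rho<2$, and it satisfies symbol estimates up to any given order $m$ if $N\geq 2m+4$. The construction uses resonances which act on slow particles as a perfectly absorbing boundary and send them back at high speed.
\end{abstract}

\maketitle

\section{Introduction}

We show in this paper that asymptotic completeness is false, in general, for short-range $N$-body systems whose interaction is periodic in time. The obstruction is a quantum Fermi accelerator: a state in which the particles never stop colliding and gain an unbounded amount of energy.\\

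Consider $N$ particles governed by the Hamiltonian
\begin{equation}\label{def-H}
H(t)=-\frac12\Delta+\sum_{1\leq i<k\leq N}V(t,x_k-x_i),
\end{equation}
where $V(t,y)=O(|y|^{-\rho})$ for some $\rho>1$. Asymptotic completeness means that every solution is, for large times, a superposition of freely moving bound clusters. For time-independent potentials this is the theorem of Sigal and Soffer \cite{SS87}; see \cite{Gra90,Yaf93} for other proofs and \cite{Der93} for long-range forces. It holds for every $N$ and in every dimension, and it is the main achievement of the commutator method of Mourre \cite{Mou81,PSS81}. The counterexamples of Yafaev \cite{Yaf96} concern long-range potentials, with $\rho<\frac12$.\\

One would like to have the same theory for systems which exchange energy with their environment. When energy is absorbed, Mourre's method was extended by Royer \cite{Roy10,Roy14}, the second paper covering absorption on a boundary or on a hyperplane. When energy is supplied by a periodic drive, completeness for two particles goes back to Yajima \cite{Yaj77} and Howland \cite{How79}. Three particles were treated under stronger assumptions by Korotyaev \cite{Kor85} and Nakamura \cite{Nak86}, and M{\o}ller and Skibsted \cite{MS04} developed Mourre theory for every $N$. Completeness for general $N$ has remained open. The problem is recalled in \cite{Ski24}, and the recent work \cite{Ski26} approaches it through a subspace of states of finite energy. The difficulty is that no conservation law bounds the kinetic energy.\\

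We prove that this difficulty cannot be overcome. Given $\rho<2$, $m\geq 0$ and $N\geq 2m+4$, we find a potential on the line, $2\pi$-periodic in time, such that
\begin{equation}\label{hyp-V}
|\partial_t^i\partial_y^lV(t,y)|\leq\varepsilon\langle y\rangle^{-\rho-l}\qquad(2i+l\leq m)
\end{equation}
with $\varepsilon$ as small as we wish, and a state whose momentum exceeds $\exp(c(\log t)^{1/(N-1)})$ with probability tending to one (Theorem \ref{th-main}). Such a state is orthogonal to all the bound states and all the scattering channels. Thus completeness fails for four particles with a bounded short-range potential, and no assumption of the form \eqref{hyp-V} with $\rho<2$ implies it for all $N$. Our construction is one-dimensional. It gives no information for $N=3$, for $\rho\geq2$, or when $N$ is fixed and \eqref{hyp-V} is required for all $m$.\\

The proof has two parts. The first is a sequence of collisions in which two neighbouring particles approach slowly and separate quickly. The order of the collisions is chosen so that the incoming relative momentum is known with extreme precision, even though the initial momenta fill an open set. The second is a sequence of narrow resonances, one for each collision, which perform these transitions with probability close to one. Acceleration by repeated collisions is Fermi's idea \cite{Fer49}, and our sequence, read backwards, resembles the inelastic collapse of a granular gas \cite{MY92}. The tuning of a resonance to obtain perfect absorption is known in optics as critical coupling (see \cite{CGCS10}). All the statements we need about these mechanisms are proved below.\\

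Section \ref{sec-def} contains the definitions. In Section \ref{sec-coll} we describe the model which guides the construction and we build the sequence of collisions. The main theorem is stated and proved in Section \ref{sec-main}, up to a two-body result whose proof occupies Section \ref{sec-two}. In Section \ref{sec-cons} we draw the consequences for completeness and for dissipative perturbations.\\

The following notation is used throughout. We set $\T=\R/2\pi\mathbb Z$, $D=-i\nabla$ and $\langle y\rangle=(1+y^2)^{1/2}$. The collisions are indexed by $n$. We write $a\lesssim b$ for $a\leq Cb$ and $a\prec b$ for $a\leq Cn^Cb$, where $C$ does not depend on $n$ or on the variables at hand. The symbol $\en$ stands for any quantity which is uniformly $O(n^{-k})$ for every $k$. We fix a non-increasing $\chi\in C^\infty(\R)$, equal to 1 on $]-\infty,1]$ and to 0 on $[2,+\infty[$.

\section{Time-periodic systems and associated scattering channels}\label{sec-def}

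Let $X=\{x\in\R^N:\sum x_i=0\}$. Let $V$ be real, bounded and continuous on $\T\times\R$. We denote by $U(t,s)$ the unitary propagator of \eqref{def-H} on $L^2(X)$.

A partition $b$ of $\{1,\dots,N\}$ into clusters gives an orthogonal decomposition $X=X^b\oplus X_b$ into internal variables and centres of mass. If we remove the interactions between different clusters, the propagator becomes $U_b(t,0)=U^b(t,0)\otimes e^{it\Delta_{X_b}/2}$. Let $\Hc^b_{\rm pp}$ be the closed span of the eigenvectors of $U^b(2\pi,0)$.

\begin{definition}
A vector $\psi\in L^2(X)$ is a \emph{channel state} if there are a partition $b$ and $\phi\in\Hc^b_{\rm pp}\otimes L^2(X_b)$ such that $\nr{U(t,0)\psi-U_b(t,0)\phi}\to0$ as $t\to+\infty$. The system is \emph{asymptotically complete} if the channel states span a dense subspace.
\end{definition}

The partition with one cluster gives the bound states. The others give the ranges of the usual channel wave operators. We also set
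\[
\Hc_\infty=\Big\{\psi\in L^2(X):\ \forall R>0,\ \lim_{t\to+\infty}\nr{\1{|D|\leq R}U(t,0)\psi}=0\Big\}.
\]

\begin{lemma}\label{lem-orth}
The space $\Hc_\infty$ is orthogonal to all the channel states. Its dimension is zero or infinite.
\end{lemma}

\begin{proof}
If $\phi^b$ is an eigenvector of $U^b(2\pi,0)$, the orbit $\{U^b(t,0)\phi^b\}$ is relatively compact. The momentum in $X_b$ is conserved by $U_b$. By density we get $\sup_t\nr{\1{|D|>R}U_b(t,0)\phi}\to0$ as $R\to\infty$, for all $\phi\in\Hc_{\rm pp}^b\otimes L^2(X_b)$. This gives the orthogonality. Moreover $\Hc_\infty$ is invariant under $U(2\pi,0)$ and contains no eigenvector of this operator.
\end{proof}

Our particles will keep their order on the line. We call \emph{walls} the elements of $\Wc=\{1,\dots,N-1\}$. With $(e_i)$ the canonical basis of $\R^N$, we set for $w\in\Wc$ and $x,p\in X$
\[
\alpha_w=e_{w+1}-e_w,\qquad y_w(x)=\alpha_w\cdot x,\qquad a_w(p)=\tfrac12\alpha_w\cdot p,\qquad \Pi_wp=p-a_w(p)\alpha_w .
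\]
The relative momenta $a_w(p)$ are coordinates on $X$. The orthogonal projection $\Pi_w$ replaces $a_w$ by 0, adds $a_w/2$ to $a_{w\pm1}$, and decreases $|p|^2$ by $2a_w^2$. In particular it preserves the cone
\[
\Cc=\{p\in X:\ a_w(p)\geq0\text{ for all }w\}.
\]
For a non-empty interval $I\subset\Wc$, let $Q_I$ be the orthogonal projection on the span of the $\alpha_w$, $w\in I$. If $w\in I$, then $\Pi_w$ commutes with $Q_I$ and does not change $(1-Q_I)p$.

\begin{lemma}\label{lem-cone}
\begin{enumerate}[(i)]
\item For $p,\xi\in\Cc$ we have $Q_Ip\cdot\xi\gtrsim|Q_Ip|\,|Q_I\xi|$. This remains true for $p,\xi\in X$ if, for each of them, the negative coordinates with index in $I$ are small enough compared with the largest coordinate with index in $I$.
\item If the interval $J$ is obtained by adding one wall to $I$, then $|(Q_J-Q_I)p|\gtrsim|Q_Jp|$ for $p\in\Cc$.
\end{enumerate}
\end{lemma}

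\begin{proof}
We have $Q_Ip\cdot\xi=(|I|+1)^{-1}\sum_{i<k}(p_k-p_i)(\xi_k-\xi_i)$, where $i$ and $k$ run over the particles adjacent to a wall of $I$. This is a combination with positive coefficients of all the products $a_v(p)a_w(\xi)$, $v,w\in I$, which gives (i). Next, $|(Q_J-Q_I)p|$ is proportional to the distance between the momentum of the additional particle and the mean momentum of the others. For $p\in\Cc$ this is a combination with positive coefficients of all the $a_w(p)$, $w\in J$.
\end{proof}

\section{The absorbing wall and the sequence of collisions}\label{sec-coll}

We begin with the model which motivates this section. On the half-line $y>0$, consider the dissipative boundary condition $u'(0)=-iau(0)$ with $a>0$, as in \cite[Section 3]{Roy14}. The wave $e^{-iqy}$ is reflected with amplitude $(q-a)/(q+a)$, so it is completely absorbed if $q=a$. A periodic potential can imitate this boundary. Since it conserves probability, the absorbed wave must come back, with a momentum $K=\sqrt{q^2+j}$ where $j$ is an integer. Collisions of this type, with $q$ almost zero, can follow each other forever. For three particles the momenta may evolve like
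\[
(-1,-1,2)\to(-4,2,2)\to(-4,-4,8)\to\cdots
\]
However, a potential with $m$ bounded derivatives can only be expected to give a momentum $K$ in a window of energies of width $K^{-2m-1}$. We therefore need a sequence of collisions in which $q$ is determined with this precision. This is statement (iii) below. We set $\theta=1/(2N)$.

\begin{proposition}\label{prop-coll}
Let $N\geq4$ and $A\geq2$. There exist $n_1\in\N$ and, for $n\geq n_1$, walls $\s_n$, positive integers $j_n=K_n^2$, numbers $P_n$, and open sets $\Uc_n\subset X$ with points $p_n\in\Uc_n$, which have the following properties. The maps
\[
\Phi_n(p)=\Pi_{\s_n}p+\sqrt{j_n+a_{\s_n}(p)^2}\;\alpha_{\s_n}
\]
satisfy $\Phi_n(p_n)=p_{n+1}$ and $\Phi_n(\Uc_n)=\Uc_{n+1}$. We have $|\s_{n+1}-\s_n|=1$, and:
\begin{enumerate}[(i)]
\item $\exp(cn^{1/(N-2)})\leq P_n\leq P_{n+1}\lesssim P_n$, $\ P_n^\theta\lesssim K_n\lesssim P_n$ and $|p_n|=P_n+O(1)$.
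\item $q_n:=-a_{\s_n}(p_n)=n^{-A}+\en$, and $a_w(p_n)\gtrsim P_n^\theta$ for $w\neq\s_n$.
\item The diameter of $\Uc_n$ is $O(1/P_n)$, and for $p\in\Uc_n$
\[
|a_{\s_n}(p)+q_n|\leq\delta_n:=P_n^{-1/2}K_n^{3-N}\leq q_n/2 .
\]
\item The intersection of $\Uc_n$ with any line parallel to $\alpha_{\s_n}$ has diameter $O(1/D_n)$, where
\[
D_n=\prod_{l=n_1}^{n-1}\frac{K_l}{2q_l}.
\]
\end{enumerate}
\end{proposition}

We first treat the limiting case $q=0$, with no condition of integrality. Read backwards in time, a collision is then one of the projections $\Pi_w$.

\begin{lemma}\label{lem-ideal}
There exist $\s_n\in\Wc$ and $p_n^*\in\Cc$ for $n\geq1$, with $|\s_{n+1}-\s_n|=1$ and $p_n^*=\Pi_{\s_n}p^*_{n+1}$, such that $P_n=|p_n^*|$ and $K_n^*=a_{\s_n}(p_{n+1}^*)$ satisfy:
\begin{enumerate}[(i)]
\item $2\leq P_n\leq P_{n+1}\lesssim P_n$ and $K_n^*\geq2^{-N^2}P_n^\theta\geq1$.
\item If $2\leq\nu\leq n$ and $\s_{\nu-1}\notin I:=\{\s_\nu,\dots,\s_n\}$, then $a_w(p^*_\nu)\leq P_\nu^\theta$ for all $w\in I$.
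\end{enumerate}
\end{lemma}

\begin{proof}
We say that a wall $w$ is \emph{heavy} for $p\in\Cc$ if $a_w(p)\geq|p|^\theta$. Fix a large constant $P_*$. Every $p\in\Cc$ with $|p|\geq P_*$ has a heavy wall. We start from such a vector and let a walker move on $\Wc$. Each time the walker visits a wall $w$, we replace $p$ by $\Pi_wp$. The first wall visited is a heavy one. After that, the \emph{target} is the heavy wall which has been visited most recently, the walls never visited being ranked last in a fixed order. The target is not the current wall, whose coordinate vanishes, and the walker makes one step towards it. We stop as soon as $|p|<P_*$.

As long as no heavy wall is visited, the heavy walls remain heavy and keep their relative ranks. The target then changes only when a new wall becomes heavy, hence fewer than $N$ times. So a heavy wall is visited at least once every $N^2$ steps. The coordinate removed at one step is at least half of the one removed at the previous step. Thus it is always at least $2^{-N^2}|p|^\theta$, and the process stops. After a step, a neighbouring coordinate is at least half of the one removed, so $|p|$ decreases by a bounded factor.

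We number the vectors and the walls in reverse order, starting from the final vector $p_1^*$. Then (i) holds if $P_*$ is large. In the situation of (ii), the walls of $I$ are those visited most recently when the vector is $p_\nu^*$. If one of them were heavy, the target would be in the interval $I$, and so would $\s_{\nu-1}$. This gives (ii).

The length of the sequence goes to infinity with the norm of the starting vector, and $P_n\leq C^nP_*$. A diagonal extraction gives an infinite sequence with the same properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-coll}]
\stepp We take $\s_n$, $p_n^*$ and $P_n$ from Lemma \ref{lem-ideal}. We claim that, before time $n$, the walk $(\s_l)$ cannot stay in an interval $I$ of $k$ walls for more than $m_k=(C\log P_n)^{k-1}$ consecutive steps. This is clear for $k=1$. If it holds for $k-1$, any block of $\lfloor m_{k-1}\rfloor+1$ consecutive steps in $I$ visits all of $I$. Read such a block backwards, starting from a vector $p$. A coordinate does not decrease before it is removed, so $|Q_Ip|^2$ loses at least $2\max_{w\in I}a_w(p)^2\gtrsim|Q_Ip|^2$. Since $1\leq|Q_Ip_{l+1}^*|\leq P_n$ when $\s_l\in I$ and $l<n$, there are $O(\log P_n)$ successive blocks. This proves the claim. With $I=\Wc$ it gives the lower bound on $P_n$ in (i). In particular every negative power of $P_n$ is $\en$.

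If the walk eventually stayed in an interval $I$ of $N-2$ walls, then $(1-Q_I)p_n^*$ would be eventually constant, and $P_n$ would be bounded by Lemma \ref{lem-cone}(ii). So every wall is visited infinitely often. Let $w\neq\s_n$ and let $l>n$ be the first index with $\s_l=w$. Then
\begin{equation}\label{eq-other}
a_w(p_n^*)\geq a_w(p^*_{l-1})\geq K^*_{l-1}/2\gtrsim P_n^\theta .
\end{equation}

\stepp We now restore the incoming momenta and the integrality. Let
\[
p_n^0=p_n^*-\sum_{l\geq n}l^{-A}\,\Pi_{\s_n}\cdots\Pi_{\s_{l-1}}\alpha_{\s_l}=p_n^*+O(1/n).
\]
Then $p_n^0=\Pi_{\s_n}p^0_{n+1}-n^{-A}\alpha_{\s_n}$. We set $j_n=\lceil a_{\s_n}(p_{n+1}^0)^2\rceil$, so that $K_n=K_n^*+O(1)$. For $n_0$ large we set $p_{n_0}=p_{n_0}^0$ and $p_{n+1}=\Phi_n(p_n)$. As long as $d_n=p_n-p_n^0$ satisfies $|d_n|\leq1$, we have
\[
d_{n+1}=\Pi_{\s_n}d_n+O(1/K_n).
\]
Since $\sum1/K_n<\infty$, this holds for all $n\geq n_0$. For $\xi\in\Cc$ we have $p_n^*\cdot\Pi_{\s_{n-1}}\cdots\Pi_{\s_l}\xi=p_l^*\cdot\xi$. As $\Cc$ contains a basis of $X$, Lemma \ref{lem-cone}(i) gives $\nr{\Pi_{\s_{n-1}}\cdots\Pi_{\s_l}}\lesssim P_l/P_n$. Hence
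\[
|d_n|\lesssim\sum_{l<n}\frac{P_{l+1}}{P_n}P_l^{-\theta}\lesssim nP_n^{-\theta}=\en .
\]
With \eqref{eq-other}, this completes the proof of (i) and (ii).

\stepp Let $n_1\geq n_0$ be large, and let $\Uc_{n_1}$ be a ball of centre $p_{n_1}$ and radius $r\leq1$. Let $(\tilde p_n)$ be an orbit which starts in this ball. The maps $\Phi_n$ are 1-Lipschitz, so $\tilde p_n=p_n^*+O(1)$. A tangent vector along this orbit evolves by
\[
\xi_{n+1}=\Pi_{\s_n}\xi_n+\kappa_nb_n\alpha_{\s_n},\qquad b_n=a_{\s_n}(\xi_n),\qquad\kappa_n=O(1/K_n).
\]
Assume that $\xi_{n_1}\in\Cc$ and $|\xi_{n_1}|=1$. By induction we have $b_n\geq0$, $a_w(\xi_{n+1})\geq0$ for $w\neq\s_n$, and $a_{\s_n\pm1}(\xi_{n+1})\geq b_n/4$. Indeed, step $n$ adds $(1-\kappa_n)b_n/2$ to the coordinates of index $\s_n\pm1$. The only coordinate of $\xi_n$ which may be negative is one of these, and it is equal to $\kappa_{n-1}b_{n-1}\geq-4|\kappa_{n-1}|b_n$.

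By this and \eqref{eq-other}, Lemma \ref{lem-cone}(i) applies to $\tilde p_n$ and $\xi_n$ for every interval $I$ with at least two walls, and $|Q_I\tilde p_n|$ is comparable to $|Q_Ip_n^*|$. If $\s_l\in I$, then $|Q_I\Phi_l(p)|^2=|Q_Ip|^2+2j_l$. By differentiation, $Q_I\tilde p_{l+1}\cdot\xi_{l+1}=Q_I\tilde p_l\cdot\xi_l$. Therefore
\begin{equation}\label{eq-dual}
|Q_I\xi_{\nu'}|\lesssim\frac{|Q_Ip_\nu^*|}{|Q_Ip_{\nu'}^*|}\,|Q_I\xi_\nu|\qquad\text{if }|I|\geq2\text{ and }\s_l\in I\text{ for }\nu\leq l<\nu' .
\end{equation}
In particular $|\xi_n|\lesssim P_{n_1}/P_n$, which bounds the diameter of $\Uc_n$.

Let $n$ be so large that all the walls are visited between $n_1$ and $n$. For $1\leq k\leq N-2$, let $\nu_k$ be the smallest index such that $I_k=\{\s_{\nu_k},\dots,\s_n\}$ has $k$ elements. Thus $n=\nu_1>\dots>\nu_{N-2}>n_1$. We set $I_{N-1}=\Wc$. Lemma \ref{lem-ideal}(ii) gives $|Q_{I_k}p^*_{\nu_k}|\lesssim P_n^\theta$, and Lemma \ref{lem-cone}(ii) gives
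\[
|Q_{I_{k+1}}p^*_{\nu_k}|\geq|(Q_{I_{k+1}}-Q_{I_k})p^*_{\nu_k}|=|(Q_{I_{k+1}}-Q_{I_k})p^*_{n+1}|\gtrsim|Q_{I_{k+1}}p^*_{n+1}| .
\]
The right-hand side is at least $K_n^*$, and at least $P_n$ if $k=N-2$. By \eqref{eq-dual} we obtain
\[
|Q_{I_k}\xi_{\nu_k}|\lesssim\frac{P_n^\theta}{K_n}|Q_{I_{k+1}}\xi_{\nu_{k+1}}|\quad(1\leq k\leq N-3),\qquad|\xi_{\nu_{N-2}}|\lesssim\frac{P_{n_1}}{P_n}.
\]
Since $(N-3)\theta\leq\frac12$, it follows that $|b_n|\lesssim P_{n_1}\delta_n$. By linearity this holds for any unit vector $\xi_{n_1}$. With a constant which depends on $n_1$, it also holds for the finitely many remaining $n$. We integrate along the radii of $\Uc_{n_1}$ and choose $r$ small to get (iii).

\stepp By (iii), $\Phi_l$ is a diffeomorphism from $\Uc_l$ to $\Uc_{l+1}$. Consider two points of $\Uc_n$ on a line parallel to $\alpha_{\s_n}$. We write the difference of their preimages in $\Uc_l$ as $v_l=g_l\alpha_{\s_l}+v_l'$, with $v_l'\perp\alpha_{\s_l}$. Then $v_n'=0$ and, by (iii),
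\[
|v_l'|\leq|v_{l+1}|,\qquad|g_l|=\frac{K_l}{q_l}(1+\epsilon_l)\Big|-\frac{g_{l+1}}2+a_{\s_l}(v'_{l+1})\Big| .
\]
Since $n_1$ is large, a downward induction gives $|v'_l|\lesssim|g_l|q_l/K_l$ and $|g_l|=\frac{K_l}{2q_l}(1+\epsilon_l)|g_{l+1}|$. As $|g_{n_1}|\leq2$, we get (iv).
\end{proof}

\section{Unbounded growth of the energy}\label{sec-main}

Here is our main result.

\begin{theorem}\label{th-main}
Let $m\geq0$ be an integer, $N\geq2m+4$, $\rho<2$ and $\varepsilon>0$. There exists a non-negative $V\in C^\infty(\T\times\R)$, even in $y$ and satisfying \eqref{hyp-V}, with the following property. For some non-zero $\psi\in L^2(X)$ and some $c>0$ we have
\begin{equation}\label{eq-main}
\nr{\1{|D|\leq\Lambda(t)}U(t,0)\psi}+\nr{\1{|x|\leq t\Lambda(t)}U(t,0)\psi}\xrightarrow[t\to+\infty]{}0,
\end{equation}
where $\Lambda(t)=\exp\big(c(\log t)^{1/(N-1)}\big)$. Moreover $\psi$ can be chosen symmetric, or antisymmetric, under the permutations of the particles.
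\end{theorem}

We can assume that $\rho\geq\frac32$. We fix
\begin{equation}\label{def-A}
A>\frac{38+4m}{2-\rho}
\end{equation}
and use the sequences of Proposition \ref{prop-coll}. The potential is given by the next proposition, which is proved in Section \ref{sec-two}. For $0<q<\frac12$ and $l\geq0$ we write $k_l=\sqrt{q^2+l}$.

\begin{proposition}\label{prop-two}
There exists a non-negative $V\in C^\infty(\T\times\R)$, even in $y$ and satisfying \eqref{hyp-V}, such that the following holds for $n$ large and $Y\geq e^n$. There are a real potential $V^Y$ on $\T\times\R$ with $|V-V^Y|\lesssim Y^{-\rho}$, a complex number $\omega$ of modulus one and, for $|q-q_n|\leq\delta_n$, functions $u_q$ on $\T\times\R$, measurable in $q$, such that:
\begin{enumerate}[(i)]
\item $u_q=0$ for $y\leq n$, and $\sup_y\nr{u_q(\cdot,y)}_{L^2(\T)}\leq e^{Cn}$.
\item $r_q:=(i\partial_t+\partial_y^2-V^Y+q^2)u_q$ satisfies $\nr{r_q}_{L^2(\T\times\R)}\leq e^{-n^3}$.
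\item For $y\geq Y$ we have, with $j=j_n$,
\begin{equation}\label{eq-exp}
u_q=e^{-iqy}+\omega\sqrt{q/k_j}\,e^{ik_jy-ijt}+h_q,\qquad h_q=\sum_{l\geq0}\sum_\pm b_l^\pm(q)e^{\pm ik_ly-ilt},
\end{equation}
where
\begin{equation}\label{eq-coeff}
\sum_{l\geq0}\sum_\pm k_l\Big(1+\frac{k_l}{K_n}\Big)|b_l^\pm(q)|^2\lesssim n^{-16}q .
\end{equation}
\end{enumerate}
\end{proposition}

Collision $n$ will take place at times of order $t_n=D_n/q_n$. Since $K_n/q_n\to\infty$, and by Proposition \ref{prop-coll}(i), we have
\begin{equation}\label{eq-tn}
D_{n+1}=\frac{K_nt_n}2,\qquad\frac{\log t_n}n\to\infty,\qquad\log t_{n+1}\lesssim n\log P_n\lesssim\min\big(n^2,(\log P_n)^{N-1}\big).
\end{equation}
We apply Proposition \ref{prop-two} with $Y=t_n^{3/4}$ and denote by $\omega_n$ the corresponding phase. For the first values of $n$ we set $\omega_n=1$.

For collision $n$ we use the variables $y=y_{\s_n}(x)$ and $z=\Pi_{\s_n}x$, and we write $p=\zeta-q\alpha_{\s_n}$ with $\zeta\perp\alpha_{\s_n}$. Then
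\[
p\cdot x=\zeta\cdot z-qy,\qquad\tfrac12|p|^2=\tfrac12|\zeta|^2+q^2,\qquad\tfrac12\Delta=\tfrac12\Delta_z+\partial_y^2 .
\]
We choose a real $f_{n_1}\in C_0^\infty(\Uc_{n_1})$ of norm 1 in $L^2(X)$, and we define $f_{n+1}\in C_0^\infty(\Uc_{n+1})$ by
\[
f_{n+1}(\Phi_n(p))=\omega_n\sqrt{k_{j_n}/q}\;f_n(p).
\]
Then $\nr{f_n}=1$ for all $n$.

\begin{lemma}\label{lem-H1}
We have $\nr{\nabla f_n}\lesssim D_n$.
\end{lemma}

\begin{proof}
Let $\partial_n=\alpha_{\s_n}\cdot\nabla$. The definition of $f_{n+1}$ gives
\[
\nr{\nabla_\zeta f_{n+1}}=\nr{\nabla_\zeta f_n},\qquad\nr{\partial_nf_{n+1}}\leq\frac{K_n}{q_n}(1+\en)\Big(\nr{\partial_nf_n}+\frac C{q_n}\Big).
\]
Moreover $\partial_{n+1}+\frac12\partial_n$ is a derivative with respect to $\zeta$. Hence $X_n=\nr{\partial_nf_n}/D_n$ and $X_n'=\nr{\nabla f_n}/D_n$ satisfy
\[
X_{n+1}\leq X_n+\en(1+X_n'),\qquad X'_{n+1}\leq CX_n+\en(1+X_n').
\]
Let $\bar X_n=1+\max_{l\leq n}X_l$. The second inequality gives $X_n'\lesssim\bar X_n$. The first then gives $\bar X_{n+1}\leq(1+\en)\bar X_n$, so both sequences are bounded.
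\end{proof}

For $f\in C_0^\infty(\Uc_n)$ and a family of functions $v_q(t,y)$, we set
\[
[f,v](t,x)=(2\pi)^{-\frac{N-1}2}\int_Xf(p)\,e^{i\zeta\cdot z-it|p|^2/2}\,v_q(t,y)\,dp .
\]
We apply the Plancherel theorem in $z$ and the Cauchy--Schwarz inequality in $q$. By Proposition \ref{prop-coll}(iv) we get
\begin{equation}\label{eq-slab}
\int\big|[f,v](t,z,y)\big|^2dz\lesssim\frac1{D_n}\int_X|f(p)|^2\,|v_q(t,y)|^2\,dp .
\end{equation}
The function $\Psi_n=[f_n,e^{-iqy}]$ is a solution of the free equation. For all $t$ and $y$ it satisfies
\begin{equation}\label{eq-free}
\int\big(|\Psi_n|^2+q_n^{-2}|\partial_y\Psi_n|^2\big)\,dz\lesssim\frac1{D_n},\qquad\nr{(x-tD)\Psi_n(t)}=\nr{\nabla f_n}\lesssim D_n .
\end{equation}
With Proposition \ref{prop-coll}(iii), the last bound gives
\begin{equation}\label{eq-loc}
\nr{(x-tp_n)\Psi_n(t)}\lesssim D_n+t/P_n\qquad(t\geq0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th-main}]
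\stepp Let $n$ be large and $W=[f_n,u]$. The second term of \eqref{eq-exp} contributes exactly $\Psi_{n+1}$, so
\begin{equation}\label{eq-W}
W=\1{y>0}(\Psi_n+\Psi_{n+1}+h)+\varrho,\qquad h=[f_n,h_q],
\end{equation}
where $\varrho$ is supported in $\{0\leq y\leq Y\}$. The functions $q\mapsto\pm k_l$ have disjoint ranges and $dk_l/dq=q/k_l$. Thus the Plancherel theorem and \eqref{eq-coeff} give $\nr{h(t)}\lesssim n^{-8}$. By \eqref{eq-slab} and \eqref{eq-tn}, the integral of $\nr{\varrho(t)}^2$ over any period is at most $e^{Cn}Y/D_n=\en$. We can therefore choose
\[
\tau_n\in n^{-4}t_n+[0,2\pi]\quad\text{and}\quad T_n\in n^4t_n+[0,2\pi]
\]
such that $\nr{\varrho(\tau_n)}+\nr{\varrho(T_n)}=\en$. We have $\tau_n<T_n<\tau_{n+1}$.

In the sense of distributions, $(i\partial_t+\frac12\Delta-V^Y(t,y))W=[f_n,r]$. By \eqref{eq-slab}, the right-hand side is $O(e^{-n^3})$ in $L^2$ over any period. Hence $W$ is continuous with values in $L^2(X)$, the Duhamel formula applies, and $\nr{W(t)}\lesssim1$ for all $t$. The same argument gives $\nr{[f,u](t)}\lesssim\nr f$ for all $f\in C_0^\infty(\Uc_n)$. Let $\zeta_n=\Pi_{\s_n}p_n=\Pi_{\s_n}p_{n+1}$. With $f=i\nabla_\zeta f_n$ and $f=(\zeta-\zeta_n)f_n$ we obtain
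\begin{equation}\label{eq-JW}
\nr{(z-tD_z)W(t)}\lesssim D_n,\qquad\nr{(D_z-\zeta_n)W(t)}\lesssim1/P_n .
\end{equation}
The same two bounds hold for $\Psi_{n+1}$.

\stepp We now define an approximate solution on $[\tau_n,\tau_{n+1}]$. We write $K=K_n$ and $y'=y_{\s_{n+1}}(x)$, and we set
\[
L=\frac{Kt_n}{10\,n^4}=\frac{D_{n+1}}{5\,n^4}\geq Y,\qquad\eta(t,z)=\chi\big(|z/t-\zeta_n|\big).
\]
Note that $\tau_{n+1}\lesssim L/q_{n+1}$. We set $\Xi_n=\eta Z$, where
\[
Z=\begin{cases}
\chi(y/L)\,W+\big(1-\chi(y/L)\big)\big(1-\chi(y'/L)\big)\Psi_{n+1}&\text{if }\tau_n\leq t\leq T_n,\\[2pt]
\big(1-\chi(2y/(Kt))\big)\big(1-\chi(y'/L)\big)\Psi_{n+1}&\text{if }T_n<t\leq\tau_{n+1}.
\end{cases}
\]
The function $y'+y/2$ only depends on $z$. So does $y_w$ if $|w-\s_n|\geq2$, and so does $y_w-y'$ if $w$ is the neighbour of $\s_n$ other than $\s_{n+1}$. On the support of $\eta$, these functions differ by $O(t)$ from their values at $tp_{n+1}$. By Proposition \ref{prop-coll}(ii) the last two are at least $t$, and
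\begin{equation}\label{eq-geom}
y'+y/2=(K+O(1))\,t\geq9L .
\end{equation}
In particular $\chi(y/L)\chi(y'/L)$ vanishes near the support of $\eta$. On the support of $\Xi_n$ we thus have
\begin{equation}\label{eq-supp}
y\geq n,\qquad y'\geq L,\qquad y_w\geq t\quad\text{for }w\notin\{\s_n,\s_{n+1}\}.
\end{equation}

\stepp We claim that $\nr{(i\partial_t-H(t))\Xi_n}$ has integral $O(n^{-2})$ on each of the two time intervals. There are five contributions.

(a) By \eqref{eq-supp}, the interactions of all the pairs other than $(\s_n,\s_n+1)$ are $O(L^{-\rho}+t^{-\rho})$. The interaction of this pair is $O(L^{-\rho})$ in the terms of $Z$ which contain $\Psi_{n+1}$. With the error in the equation for $W$, this contributes at most a constant times
\[
\tau_{n+1}L^{-\rho}+\tau_n^{1-\rho}+T_n\big(Y^{-\rho}+e^{-n^3}\big)=\en .
\]
Here we used $\rho\geq\frac32$ and \eqref{eq-tn}.

(b) For a smooth function $F$ we have
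\begin{equation}\label{eq-comm}
\big[i\partial_t+\tfrac12\Delta,F(x/t)\big]=t^{-2}\big(-i(\nabla F)(x/t)\cdot(x-tD)+\tfrac12(\Delta F)(x/t)\big).
\end{equation}
By \eqref{eq-JW}, $\nr{(z-tD_z)Z}\lesssim D_n+t/L$. So the commutator with $\eta$ contributes $O(D_n/\tau_n+L^{-1}\log\tau_{n+1})=O(n^{4-A})$.

(c) By \eqref{eq-comm} and \eqref{eq-free}, the commutator with $\chi(2y/(Kt))$ on the second interval contributes $O(D_{n+1}/(KT_n))+\en=O(n^{-4})$.

(d) The commutator with $\chi(y'/L)$ acts on $\Psi_{n+1}$ and is supported in $\{L\leq y'\leq2L\}$. By \eqref{eq-free} at step $n+1$ it contributes at most a constant times
\[
\tau_{n+1}\Big(\frac{q_{n+1}}L\Big(\frac L{D_{n+1}}\Big)^{1/2}+\frac1{L^2}\Big)\lesssim n^{-2}.
\]

(e) On the first interval, the commutator with $\chi(y/L)$ acts on $W-\Psi_{n+1}$. It is supported in $\{L\leq y\leq2L\}$, where this function equals $[f_n,e^{-iqy}+h_q]$. By \eqref{eq-coeff},
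\[
\nr{\partial_y(e^{-iqy}+h_q)(\cdot,y)}_{L^2(\T)}^2\lesssim q_n^2+n^{-16}q_nK\lesssim n^{-16}q_nK .
\]
We use \eqref{eq-slab} on each period. The contribution is at most a constant times
\[
T_n\Big(\frac1L\Big(\frac{L\,n^{-16}q_nK}{D_n}\Big)^{1/2}+\frac1{L^2}\Big)\lesssim n^{-2}.
\]
This proves the claim.

\stepp We turn to the ends of the intervals. Let $\Psi_n^+=\1{y_{\s_n}>0}\Psi_n(\tau_n)$. By \eqref{eq-loc} and \eqref{eq-JW}, for $t\geq\tau_n$ we have
\begin{equation}\label{eq-eta}
\nr{(1-\eta)\Psi_n(t)}+\nr{(1-\eta)\Psi_{n+1}(t)}\lesssim D_n/\tau_n+1/P_n\lesssim n^{-2}.
\end{equation}
At time $\tau_n$, \eqref{eq-W} gives
\[
\Xi_n=\eta\chi(y/L)\1{y>0}(\Psi_n+h)+\eta\varrho+\eta\1{y>0}\big(1-\chi(y'/L)\big)\Psi_{n+1}.
\]
By \eqref{eq-geom} the last term is supported in $\{0\leq y'\leq CL\}$, so by \eqref{eq-free} its norm is $O((L/D_{n+1})^{1/2})=O(n^{-2})$. By \eqref{eq-loc} we have $\nr{\1{y\geq L}\Psi_n(\tau_n)}\lesssim t_n/L=\en$. Thus $\nr{\Xi_n(\tau_n)-\Psi_n^+}\lesssim n^{-2}$.

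The values of $y$ at $tp_n$ and $tp_{n+1}$ are $-2q_nt$ and at least $2Kt$. So for $t\geq T_n$, \eqref{eq-loc} gives
\[
\nr{\1{y>0}\Psi_n(t)}+\nr{\1{y\leq Kt}\Psi_{n+1}(t)}\lesssim t_n/t+\en\lesssim n^{-4}.
\]
With \eqref{eq-W}, this shows that the jump of $\Xi_n$ at $T_n$ is $O(n^{-4})$. With \eqref{eq-eta}, and \eqref{eq-free} on $\{0\leq y'\leq2L\}$, it also gives $\nr{\Xi_n(\tau_{n+1})-\Psi^+_{n+1}}\lesssim n^{-2}$.

\stepp The Duhamel formula now gives $\nr{U(\tau_{n+1},\tau_n)\Psi_n^+-\Psi^+_{n+1}}\lesssim n^{-2}$. Hence $U(0,\tau_n)\Psi_n^+$ has a limit $\psi$, and
\begin{equation}\label{eq-approx}
\sup_{\tau_n\leq t\leq\tau_{n+1}}\nr{U(t,0)\psi-\Xi_n(t)}\lesssim1/n .
\end{equation}
Since $f_n$ is a constant multiple of a real function, $|\Psi_n(0,x)|$ is even in $x$, and $\nr{\1{y>0}\Psi_n(0)}^2=\frac12$. By \eqref{eq-free}, the flux of $\Psi_n$ through $\{y=0\}$ is $O(q_n/D_n)=O(1/t_n)$. Thus $\nr{\Psi_n^+}^2=\frac12+O(n^{-4})$ and $\nr\psi^2=\frac12$.

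We have $|\zeta_n|=P_n+O(1)$. Therefore $|x|\geq tP_n/2$ on the support of $\Xi_n(t)$. Moreover $\nr{(D_z-\zeta_n)\Xi_n(t)}\lesssim1$ by \eqref{eq-JW}, so $\nr{\1{|D|\leq P_n/2}\Xi_n(t)}\lesssim1/P_n$. By \eqref{eq-tn}, if $c$ is small we have $\Lambda(t)<P_n/2$ on $[\tau_n,\tau_{n+1}]$. With \eqref{eq-approx} this proves \eqref{eq-main}.

Finally $U(t,0)$ commutes with the permutations, since $V$ is even. By \eqref{eq-supp}, $\Xi_n(t)$ is supported in $\{x_1<\dots<x_N\}$. So the symmetric and antisymmetric parts of $\psi$ both have squared norm $1/(2\,N!)$, and both satisfy \eqref{eq-main}.
\end{proof}

\section{Perfectly absorbing resonances}\label{sec-two}

It remains to prove Proposition \ref{prop-two}. The potential is a sum of cells with disjoint supports. Cell $n$ is a plateau of height slightly above $q_n^2$, with a well which has a resonance at this energy. A weak travelling wave in the well couples the resonance to the momentum $K_n$. We set
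\[
\ell_n=n^{A+15},\qquad R_n=n^{A+19},\qquad M_n=P_n^{1/8}K_n^{m+1/2}\leq e^{Cn}.
\]
The assumption $N\geq2m+4$ is used through the estimate
\begin{equation}\label{eq-band}
\delta_nM_n^2\leq P_n^{-1/4}=\en .
\end{equation}
When $n$ is fixed we omit it from $\ell_n$, $M_n$, $K_n$ and $j_n$. We write $s=(y-R_n)/\ell$, and we define $s_1=O(n)$ by $\cosh s_1=M$, $s_1>0$. In this section $y_0$, $y_1$ and $y_2$ are the points where $s$ equals $-3n^3$, $s_1$ and $s_1+1$. Let
\[
\f=\frac1{\cosh s},\qquad\tilde\f=\f\int_{R_n}^y\f^{-2},\qquad\vartheta=\chi(1-3n^3-s)\,\chi(1+s-s_1),
\]
and
\[
B_n=\vartheta\Big(q_n^2+\frac{\f''}\f\Big)=\vartheta\Big(q_n^2+\frac{1-2\f^2}{\ell^2}\Big).
\]
On $[y_0,y_1]$, the functions $\f$ and $\tilde\f$ are solutions of
\begin{equation}\label{eq-ode}
v''+(q_n^2-B_n)v=0,
\end{equation}
and $\f\tilde\f'-\f'\tilde\f=1$.

\begin{lemma}\label{lem-match}
The transfer matrices of \eqref{eq-ode} between points of $[y_1,y_2]$ have norm $\prec1$. The solution which equals $e^{-iq_ny}$ for $y\geq y_2$ has the form $\af(\f+\lambda\tilde\f)$ on $[y_0,y_1]$, where
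\[
|\af|^2\Im\lambda=-q_n,\qquad|\af|\prec M,\qquad|\lambda|\prec M^{-2}.
\]
\end{lemma}

\begin{proof}
On $[y_1,y_2]$, the function $\hat E=q_n^2(1-\vartheta)+\ell^{-2}$ is non-decreasing and differs from $q_n^2-B_n$ by $O(\ell^{-2})$. So the logarithmic derivative of $|v'|^2+\hat E|v|^2$ is bounded in modulus by $\hat E'/\hat E+C/\ell$. This gives the first statement.

Write the given solution as $v=\af\f+\af'\tilde\f$. Computing the Wronskians at $y_1$, we get $|\af|\prec M$ and $|\af'|\prec1/M$. The conservation of $\Im(\bar vv')$ gives $\Im(\bar\af\af')=-q_n$. Hence $1/|\af|\prec1/M$, and we set $\lambda=\af'/\af$.
\end{proof}

Let $\beta$ be a fixed non-negative, non-zero, smooth function of $s$, supported in $]-1,1[$. Since $\Im\lambda<0$, we can define $\mu=\mu_n\in\R$ and $\gamma=\gamma_n>0$ by
\begin{equation}\label{eq-tune}
\mu\int\beta\f^2\,dy+\frac{\gamma^2}{4iK}\Big(\int\beta\f\,dy\Big)^2=\lambda .
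\end{equation}
Then
\begin{equation}\label{eq-gamma}
|\mu|\prec M^{-2},\qquad\gamma\prec K^{1/2}/M,\qquad\gamma K^m=\en .
\end{equation}
With $n_2$ large, we set
\[
V_n(t,y)=B_n+\beta\big(\mu+2\gamma\cos(Ky-jt)\big),\qquad V(t,y)=\sum_{n\geq n_2}V_n(t,|y|).
\]
Since $R_{n+1}-R_n\geq(A+19)n^3\ell_n$, the supports are disjoint. The potential $V$ is smooth, even and non-negative. For $2i+l\leq m$, \eqref{def-A} and \eqref{eq-gamma} give
\[
|\partial_t^i\partial_y^lV_n|\lesssim n^{-2A}\ell_n^{-l}\leq n^{4m-2A}R_n^{-l}=o\big(R_n^{-\rho-l}\big).
\]
Thus \eqref{hyp-V} holds if $n_2$ is large enough.

\begin{proof}[Proof of Proposition \ref{prop-two}]
\stepp We define $V^Y$ by keeping the cells with $R_\nu\leq Y/4$. It vanishes for $|y|\geq Y/2$. We first construct an exact solution on $J=[y_0,+\infty[$. We denote by $\Vc$ the restriction of $V^Y$ to $\T\times J$, by $\Vc_0$ its mean in time, and we set $\Vc_1=\Vc-\Vc_0$. Let
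\[
E=q_n^2-B_n\ \text{ on }[y_0,y_2],\qquad E=q^2-\Vc_0\ \text{ on }]y_2,+\infty[ .
\]
The cells with $\nu>n$ are lower than $q^2$: for $y>y_2$ we have $E\geq q_n^2/n$. On cell $\nu$, whose length is $O(\nu^3\ell_\nu)$, we have $|E'|\lesssim q_n^2/\ell_\nu$ and $|E''|\lesssim q_n^2/\ell_\nu^2$. Hence
\begin{equation}\label{eq-wkb}
\int_{y_2}^\infty\big|E^{-1/4}(E^{-1/4})''\big|\,dy\lesssim\frac{n^{5/2}}{q_n}\sum_{\nu>n}\frac{\nu^3}{\ell_\nu}\lesssim n^{-8}.
\end{equation}
We use the Liouville--Green approximation. Let $v_\pm=E^{-1/4}\exp(\pm i\int_{y_2}^y\sqrt E)$. For a solution of $v''+Ev=0$, write $(v,v')=\sum_\pm c_\pm(y)(v_\pm,v_\pm')$. The Wronskian of $v_+$ and $v_-$ is $-2i$, so by variation of constants $|c'|\lesssim|E^{-1/4}(E^{-1/4})''|\,|c|$.

With Lemma \ref{lem-match}, we see that the transfer matrices of $\partial_y^2+E$ between points of $[y_1,+\infty[$ have norm $\prec1$. Moreover, the solution which has the Cauchy data of $e^{-iqy}$ at $y_2$ is equal for $y\geq Y/2$ to
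\begin{equation}\label{eq-transp}
\big(e^{i\Theta(q)}+O(n^{-8})\big)e^{-iqy}+O(n^{-8})e^{iqy},\qquad\Theta(q)=\int_{y_2}^\infty\big(q-\sqrt E\big)dy .
\end{equation}
Since $|\Theta'(q)|\lesssim\int_{y_2}^\infty\Vc_0/E\prec1$, we have $\Theta(q)=\Theta(q_n)+\en$.

We extend $\f$ and $\tilde\f$ from $[y_0,y_1]$ to $J$ as solutions of $v''+Ev=0$. A right inverse of $\partial_y^2+E$ is given by
\[
(\Gamma S)(y)=\int_{y_0}^y\Gamma(y,y')S(y')\,dy',\qquad\Gamma(y,y')=\tilde\f(y)\f(y')-\f(y)\tilde\f(y').
\]
Let $g=\f$ on $[y_0,y_1]$ and $g=1/M$ on $[y_1,+\infty[$. For $y'\leq y$ we have
\begin{equation}\label{eq-Gamma}
|\Gamma(y,y')|+|\partial_y\Gamma(y,y')|\prec g(y)\big(M^2g(y')+g(y')^{-1}\big).
\end{equation}
For $y\leq y_1$ this follows from $\Gamma(y,y')=\f(y)\f(y')\int_{y'}^y\f^{-2}$, and for $y\geq y_1$ it then follows from the bound on the transfer matrices. We will use the norm $\nr v_g=\sup_J(|v|+|v'|)/g$ for functions of class $C^1$ on $J$. Note that $\nr\f_g\prec1$.

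\stepp We look for $u=\sum_{l\in\mathbb Z}u_l(y)e^{-ilt}=u_0+u_\perp$ such that
\begin{equation}\label{eq-modes}
u_l''+(q^2+l)u_l=(\Vc u)_l\qquad(l\in\mathbb Z).
\end{equation}
We first express $u_\perp$ in terms of $u_0$. For $l\neq0$ let $k_l=|q^2+l|^{1/2}\geq\frac12$. We define $G$ by $(GF)_0=0$ and
\[
(GF)_l(y)=\int_{y_0}^y\frac{\sin k_l(y-y')}{k_l}F_l(y')\,dy'\quad(l>0),\qquad(GF)_l(y)=-\int_J\frac{e^{-k_l|y-y'|}}{2k_l}F_l(y')\,dy'\quad(l<0).
\]
We denote by $\nr\cdot_1$ and $\nr\cdot_\infty$ the norms of $L^1(J,L^2(\T))$ and $L^\infty(J,L^2(\T))$. Then $\nr{GF}_\infty\lesssim\nr F_1$ and $|(GF)_l|\lesssim\nr F_1/k_l$. Since $\int_J\sup_t|\Vc|\,dy\to0$ as $n\to\infty$, the equation
\[
u_\perp=GF,\qquad F=\Vc u_\perp+\Vc_1u_0,
\]
has a unique bounded solution. It is linear in $u_0$, satisfies $\nr{u_\perp}_\infty\lesssim\nr{G\Vc_1u_0}_\infty$, and solves \eqref{eq-modes} for $l\neq0$.

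Assume that $\nr{u_0}_g\prec1$. We write $F=F^\sharp+F^\flat$ with $F^\sharp=2\gamma\beta\cos(Ky-jt)u_0$. By \eqref{eq-gamma}, $\nr{GF^\sharp}_\infty\prec\gamma/K=\en/M$. On the cells $\nu>n$ we have $|u_0|\prec1/M$, and $\sum_{\nu>n}\gamma_\nu\ell_\nu=\en$. Therefore
\begin{equation}\label{eq-flat}
\nr{u_\perp}_\infty+\Vert F^\flat\Vert_1=\en/M .
\end{equation}
The only modes of $F^\sharp$ are $F^\sharp_{\pm j}=\gamma\beta e^{\pm iKy}u_0$. We have $|(GF^\sharp)_{-j}|\prec\gamma/K^2$. In $(GF^\sharp)_j$ we write the sine as a sum of two exponentials. In the resonant one we use $k_j=K+O(1/K)$, and in the other we integrate by parts. Since $\gamma/K^2=\en/(MK)$, we obtain on the support of $\beta$
\begin{equation}\label{eq-uj}
u_j=\frac{\gamma e^{iKy}}{2iK}\int_{y_0}^y\beta u_0+\frac{\en}{MK},\qquad u_{-j}=\frac{\en}{MK}.
\end{equation}

\stepp On the support of $\beta$ we have $(\Vc_1u_\perp)_0=\gamma\beta(e^{-iKy}u_j+e^{iKy}u_{-j})$. So for $l=0$, equation \eqref{eq-modes} reads
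\[
u_0''+Eu_0=S_1u_0+S_2u_0,\qquad S_1u_0=\mu\beta u_0+\frac{\gamma^2}{2iK}\,\beta\int_{y_0}^y\beta u_0 .
\]
The imaginary part of the form of $S_1$ is $-\frac{\gamma^2}{4K}|\int\beta u_0|^2$, so $S_1$ plays the role of the absorbing wall. By \eqref{eq-gamma}, \eqref{eq-flat} and \eqref{eq-uj}, if $\nr{u_0}_g\leq1$ the remainder $S_2u_0$ is the sum of three terms. The first is $(q_n^2-q^2)\1{y\leq y_2}u_0$. The second is supported in $\{|s|\leq1\}$ and bounded by $\en/M^2$. The third is supported in $]y_2,+\infty[$ and has norm $\en/M$ in $L^1$. By \eqref{eq-Gamma} and \eqref{eq-band}, the operator $\Gamma S_2$ has norm $\en$ for $\nr\cdot_g$.

The function $S_1u_0$ is supported in $\{|s|\leq1\}$, and $|S_1u_0|\prec M^{-2}\sup_{|s|\leq1}|u_0|$. Hence $\nr{\Gamma S_1}\prec1$. The kernel of $\Gamma$ is $\prec1$ when both variables are in $\{|s|\leq1\}$, so $\nr{(\Gamma S_1)^2}\prec M^{-2}=\en$. It follows that the square of $\Gamma(S_1+S_2)$ has norm $\en$, and we can define
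\[
u_0=\big(1-\Gamma(S_1+S_2)\big)^{-1}\f,\qquad\text{with}\qquad\nr{u_0-\f-\Gamma S_1\f}_g=\en .
\]
This gives a solution of \eqref{eq-modes} with $\nr{u_0}_g\prec1$. Being given by convergent Neumann series, it is measurable in $q$. For $|s|\leq1$ we have $u_0=\f+\en$. For $s\geq1$, the choice \eqref{eq-tune} gives
\[
\Gamma S_1\f=\tilde\f\int\f\,S_1\f-\f\int\tilde\f\,S_1\f=\lambda\tilde\f+\en\f .
\]

\stepp We now compute $\af u$ for $y\geq Y/2$. By Lemma \ref{lem-match}, the Cauchy data of $\af u_0$ at $y_2$ are those of $e^{-iq_ny}$ up to $\en$, hence also those of $e^{-iqy}$. So $\af u_0$ has the form \eqref{eq-transp}.

For $l>0$, the coefficients of $e^{\pm ik_ly}$ in $\af u_l$ are
\[
\pm\frac\af{2ik_l}\int_Je^{\mp ik_ly}F_l(y)\,dy .
\]
Let $c_l^\pm$ be the contribution of $F^\flat$. By the Minkowski inequality and \eqref{eq-flat},
\[
\sum_{l>0}k_l^2|c_l^\pm|^2\lesssim|\af|^2\Vert F^\flat\Vert_1^2=\en .
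\]
The term $F^\sharp$ only contributes for $l=j$. As for \eqref{eq-uj}, this contribution is
\[
\frac{\af\gamma}{2iK}\Big(\Big(\int\beta\f\,dy+\en\Big)e^{ik_jy}+\en e^{-ik_jy}\Big).
\]
By \eqref{eq-tune} and Lemma \ref{lem-match},
\[
\frac{|\af|\gamma}{2K}\int\beta\f\,dy=\sqrt{\frac{q_n}K}=(1+\en)\sqrt{\frac q{k_j}} .
\]
So the errors in this contribution are $\en K^{-1/2}$. We conclude that the modes $l\geq0$ of $e^{-i\Theta(q_n)}\af u$ satisfy \eqref{eq-exp} and \eqref{eq-coeff}, with $\omega=-ie^{-i\Theta(q_n)}\af/|\af|$.

\stepp It remains to truncate this solution. On $[y_0,R_n-\ell]$ the modes are not coupled. Those with $l>0$ have zero Cauchy data at $y_0$, so they vanish there. On $[y_0,y_0+3]$ we have $|u_0|+|u_0'|\prec e^{-3n^3}$.

For $l<0$ we extend $u_l$ to $\R$ by its integral formula. On $]-\infty,R_n-\ell]$ and on $[Y/2,+\infty[$ it is a bounded solution of an equation $u_l''=\varkappa_lu_l$ with $\varkappa_l\geq\frac14$. By the maximum principle, $|u_l(y)|$ is at most its value at the endpoint of the half-line times $e^{-d/2}$, where $d$ is the distance to this endpoint. For a real cut-off $\tilde\chi$ supported in these half-lines, an integration by parts gives $\nr{\tilde\chi u_l'}\leq2\nr{\tilde\chi'u_l}$. Thus $\sum_{l<0}u_le^{-ilt}$ and its derivative in $y$ are $O(e^{-3n^3})$ in $L^2$ on $\T\times[y_0,y_0+3]$ and on $\T\times[Y-1,Y]$. We set
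\[
u_q=e^{-i\Theta(q_n)}\af\,\big(1-\chi(y-y_0)\big)\Big(\sum_{l\geq0}u_le^{-ilt}+\chi(y-Y+2)\sum_{l<0}u_le^{-ilt}\Big).
\]
Then (iii) holds. Since $|\af|\leq e^{Cn}$, we also have (i) and (ii).
\end{proof}

\section{Completeness and dissipative perturbations}\label{sec-cons}

Theorem \ref{th-main} and Lemma \ref{lem-orth} answer the question of the introduction.

\begin{corollary}
Let $m\geq0$ be an integer, $N\geq2m+4$, $1<\rho<2$ and $\varepsilon>0$. There exists a time-periodic pair potential satisfying \eqref{hyp-V} for which the system \eqref{def-H} on the line is not asymptotically complete. The orthogonal complement of the channel states has infinite dimension. The same is true in the bosonic and in the fermionic subspace.
\end{corollary}

By \eqref{eq-gamma}, the oscillating part of this potential, together with the derivatives which appear in \eqref{hyp-V}, decays faster than any power of $|y|$. Only the static part is responsible for the restriction $\rho<2$.

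We end by showing that absorption at short distances, however strong, does not stop the acceleration. Let $\mathfrak q$ be a non-negative bounded quadratic form on $H^1(X)$. We assume that for some $R$ it vanishes on the functions supported in $\{\min_{i\neq k}|x_i-x_k|\geq R\}$. An example is the contact absorption $\mathfrak q(u)=a\sum_{i<k}\int_{\{x_i=x_k\}}|u|^2$ with $a>0$. By \cite[Proposition 2.2]{Roy14}, the form $\frac12\nr{\nabla u}^2-i\mathfrak q(u)$ on $H^1(X)$ is associated with a maximal dissipative operator. After adding the bounded pair potentials of Theorem \ref{th-main}, we get a contractive propagator $U_{\mathfrak q}(t,s)$, $t\geq s$.

\begin{proposition}
For every $\delta>0$ there exist $s>1$ and a unit vector $\psi$ such that
\[
\nr{\1{|D|>\Lambda(t)}U_{\mathfrak q}(t,s)\psi}\geq1-\delta\qquad\text{for all }t\geq s .
\]
\end{proposition}

\begin{proof}
By \eqref{eq-supp}, all the distances between particles are at least $n$ on the support of $\Xi_n(t)$. For $n$ large, the dissipative operator therefore acts as $-\frac12\Delta$ on the regularizations of $\Xi_n(t)$ by convolution in $x$ with a kernel of small support. Passing to the limit, we see that the Duhamel formula for $\Xi_n$ holds with $U_{\mathfrak q}$ and with the same error terms. Since $U_{\mathfrak q}$ is contractive, we get
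\[
\nr{U_{\mathfrak q}(t,\tau_\nu)\Xi_\nu(\tau_\nu)-\Xi_n(t)}\lesssim1/\nu\qquad\text{for }n\geq\nu\text{ and }t\in[\tau_n,\tau_{n+1}].
\]
We have seen that $\nr{\Xi_n(t)}^2$ and $\nr{\1{|D|>\Lambda(t)}\Xi_n(t)}^2$ are both equal to $\frac12+O(1/n)$. It remains to take $s=\tau_\nu$ with $\nu$ large and to normalize $\Xi_\nu(\tau_\nu)$.
\end{proof}

\end{document}
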